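\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage[text={6in,8.6in},centering]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thmA}{Theorem}
\newtheorem{corA}[thmA]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\title[Multifractal Euler flows]{Dissipative Euler flows with prescribed intermittency and multifractal spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Riemann's non-differentiable functions are intermittent and satisfy the multifractal formalism, but they are not velocity fields of a fluid. We show that both properties occur, with prescribed exponents, in solutions of the three-dimensional Euler equations that dissipate energy. Let $\zeta$ be a concave function with $\zeta(0)=0$ and $\zeta(3)=1$, compatible with the Sobolev embedding, whose slopes lie in a compact subset of $(0,1/2]$. We construct a continuous weak solution, with any given positive analytic energy profile, whose structure functions have exactly the exponents $\zeta(p)$ and whose spectrum of singularities is given by the Frisch--Parisi formula, at every time. This includes the She--Leveque exponents. It also yields a family of flexibility theorems that joins Isett's theorem to the intermittent Onsager theorem of Novack and Vicol. The main tool is a gluing procedure that is local in space and time.
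\end{abstract}

\maketitle

\section{Introduction}

The small scales of a turbulent velocity field $u$ are described by the moments of its increments, the structure functions. They are observed to follow power laws
\[
 S_p(\ell)=\langle |u(x+l)-u(x)|^p\rangle\simeq \ell^{\zeta(p)},\qquad \ell=|l|\ll1 .
\]
Kolmogorov's theory of 1941 predicts $\zeta(p)=p/3$. Measurements support the value $\zeta(3)=1$, which is tied to the dissipation of energy, but the measured function $\zeta$ is strictly concave. In particular the flatness $S_4/S_2^2$ diverges, roughly like $\ell^{-0.1}$. This is called intermittency. Frisch and Parisi \cite{FP} attributed it to the coexistence of many H\"older exponents. Their multifractal formalism says that the points with exponent $\alpha$ form a set of dimension
\begin{equation}\label{FP}
 D(\alpha)=\inf_{p>0}\{\alpha p+3-\zeta(p)\}.
\end{equation}
The best known models for $\zeta$ are the log-normal law of Kolmogorov and Obukhov and the law of She and Leveque \cite{Frisch,SL},
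\begin{equation}\label{models}
 \zeta_{\rm LN}(p)=\frac p3-\frac{m}{18}\,p(p-3)\quad(m\approx0.2),\qquad
 \zeta_{\rm SL}(p)=\frac p9+2-2\Big(\frac23\Big)^{p/3}.
\end{equation}

These ideas have been made rigorous for functions. Jaffard proved the formalism for Riemann's non-differentiable function \cite{J96} and for generic functions in suitable spaces \cite{J00}; see also \cite{BS}. Eceizabarrena and Vila\c ca Da Rocha \cite{EV} treated the family $\sum n^{-2s}e^{2\pi i n^2x}$ and computed its flatness, both with structure functions and with high-pass filters. They pointed out that such functions have a limited reach as models of turbulence, and proposed studying the same questions in other models. The question behind this line of work, and the one we address, is whether the equations of fluid motion have dissipative solutions that behave as Frisch and Parisi described.

We consider weak solutions of the incompressible Euler equations
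\begin{equation}\label{Euler}
 \partial_tu+\dv(u\otimes u)+\nabla \pi=0,\qquad \dv u=0,\qquad x\in\T^3=\R^3/\Z^3 .
\end{equation}
Energy is conserved if $u\in L^3_tB^s_{3,\infty}$ with $s>1/3$ \cite{CET}, so $\zeta(3)=1$ is the largest value compatible with dissipation. Convex integration, in the form begun by De Lellis and Sz\'ekelyhidi \cite{DLS}, has reached this threshold in two regimes. Isett \cite{Isett} constructed non-conservative solutions in $C^{1/3-}$; see \cite{BDSV} for prescribed energy and \cite{IsettEnd} for the endpoint exponent. Novack and Vicol \cite{NV}, building on \cite{BMNV}, constructed them in $H^{1/2-}\cap L^{\infty-}$, and Giri, Kwon and Novack \cite{GKN} obtained intermittent solutions in $B^{1/3-}_{3,\infty}$ that satisfy the local energy inequality. Up to an arbitrarily small loss, the two regimes give the lower bounds $\zeta(p)\geq p/3$ and $\zeta(p)\ge\min(p/2,1)$. Their slopes at $p=3$ are $1/3$ and $0$, whereas the slope of the experimental curve is about $0.29$, so neither bound lies above that curve. We refer to \cite{DRI,Drivas} for constraints on the exponents, and to \cite{AZ} for anomalous scaling of a passive scalar. To our knowledge, no dissipative Euler flow with the exponents \eqref{models} was known.

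In this article we construct such flows. We determine all their exponents of positive order and their spectrum of singularities.

\section{Results and discussion}

\subsection{The analytical setting}
For a continuous field $u$ and $p>0$, the structure function is
\[
 S_p(\ell,t)=\frac1{4\pi}\int_{\mathbb S^2}\int_{\T^3}|u(x+\ell\omega,t)-u(x,t)|^p\,dx\,d\omega .
\]
The high-pass filter $u_{\ge N}$ keeps the Fourier modes $n\in\Z^3$ with $\max_i|n_i|\ge N$. The H\"older exponent and the spectrum of singularities are
\[
 \alpha_u(x,t)=\liminf_{r\to0}\frac{\log\sup_{|l|\le r}|u(x+l,t)-u(x,t)|}{\log r},\qquad
 D_u(\alpha,t)=\dim_{\mathcal H}\{x:\alpha_u(x,t)=\alpha\}.
\]
When $\alpha_u<1$, this agrees with the usual definition by Taylor polynomials.

\begin{defn}
A function $\zeta:[0,\infty)\to\R$ is \emph{admissible} if it is concave, $\zeta(0)=0$, $\zeta(3)=1$, and its extreme slopes $\alpha_-=\lim_{p\to\infty}\zeta(p)/p$ and $\alpha_+=\lim_{p\to0}\zeta(p)/p$ satisfy
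\[
 \alpha_->0,\qquad \alpha_+\le 1/2,\qquad \zeta(p)\le 3+\alpha_-p\quad\text{for all }p .
\]
\end{defn}

Concavity is forced by H\"older's inequality, and the last condition by the Sobolev embedding. The condition $\alpha_->0$ says that the flow is H\"older continuous. The bound $\alpha_+\le1/2$ comes from the method.

\subsection{Results}

\begin{thmA}\label{ThmA}
Let $\zeta$ be admissible and let $E:[0,T]\to(0,\infty)$ be real analytic. There is a continuous weak solution $u$ of \eqref{Euler} on $\T^3\times[0,T]$ such that, for every $t\in[0,T]$,
\[
 \frac12\int_{\T^3}|u(x,t)|^2\,dx=E(t)
 \qquad\text{and}\qquad
 \lim_{\ell\to0}\frac{\log S_p(\ell,t)}{\log\ell}=\zeta(p)\quad\text{for all }p>0 .
\]
The limit is uniform in $t$.
\end{thmA}

\begin{thmA}\label{ThmB}
The solution in Theorem~\ref{ThmA} satisfies the multifractal formalism at every time. All its H\"older exponents lie in $[\alpha_-,\alpha_+]$, each of these values is attained, and
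\[
 D_u(\alpha,t)=\inf_{p>0}\{\alpha p+3-\zeta(p)\},\qquad \alpha\in[\alpha_-,\alpha_+].
\]
The same holds when $x$ is restricted to any nonempty open set.
\end{thmA}

For these flows, the two flatnesses compared in \cite{EV} have the same exponent.

\begin{corA}\label{CorC}
For the same solution, every $t$ and every $p>2$,
\[
 \frac{S_p(\ell,t)}{S_2(\ell,t)^{p/2}}=\ell^{\,\zeta(p)-p\zeta(2)/2+o(1)},\qquad
 \frac{\|u_{\ge N}(t)\|_p^p}{\|u_{\ge N}(t)\|_2^p}=N^{-\zeta(p)+p\zeta(2)/2+o(1)} .
\]
\end{corA}

The choice $\zeta(p)=\min\{p/2,\,1+(p-3)h\}$ gives the following.

\begin{corA}\label{CorD}
Let $0<h\le1/3$. There is a weak solution of \eqref{Euler} with strictly decreasing energy that belongs to $C_t(C^{\alpha}\cap H^{s})$ for all $\alpha<h$ and all $s<(1-h)/2$.
\end{corA}

The case $h=1/3$ is the regularity class of \cite{Isett,IsettEnd}, and letting $h\to0$ one reaches the classes of \cite{NV}. We use neither result in the proof.

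\subsection{Discussion of results}
The function $\zeta_{\rm SL}$ is admissible, with $\alpha_-=1/9$ and $\alpha_+\approx0.381$. Hence there is an Euler flow that loses energy at a constant rate and has exactly the She--Leveque exponents. Its flatness exponent is $\zeta(4)-2\zeta(2)\approx-0.11$. The log-normal law is not increasing, so it has to be continued by a tangent line beyond some order $p_*\geq 3$. It is then admissible if $m\le1$, $p_*<3/m+3/2$ and $mp_*^2\le54$.

Consequently, within the admissible class, the Euler equations and the decay of the total energy place no constraint on the exponents. We do not claim that our solutions satisfy the local energy inequality, or that they are limits of Navier--Stokes flows. Whether those requirements restrict $\zeta$ is a question we leave open.

The solution is built as a multiplicative cascade. At each step the flow has a local frequency $\lambda(x,t)$ and a local amplitude $A(x,t)$, and the next step multiplies both by factors that depend on the point. The turnover time $(\lambda A)^{-1}$ therefore varies over many orders of magnitude.

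This variation is the main difficulty. The building blocks are the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DS}, with thin pipes as in \cite{BMNV,NV}, and different pipes must not cross. Isett's gluing \cite{Isett} and the Newton iteration of Giri and Radu \cite{GR} prevent crossings by separating the Reynolds stress in time. Both are nonlocal, because of the pressure, and both use a single time scale. We make the Newton iteration local. Each piece of the stress is concentrated in a short time interval, and the multipole moments that this creates are cancelled at every instant by stresses in two small regions nearby. The pressure then decays fast enough to be cut off. Since this step is local, $\lambda$ and $A$ are free to vary.

\subsection{Structure of the article}
\begin{itemize}
\item Section~\ref{S:aux} contains three technical lemmas.
\item Section~\ref{S:step} states one step of the cascade, Proposition~\ref{step}, and constructs $u$ from it.
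\item Sections~\ref{S:glue}, \ref{S:pipes} and \ref{S:new} prove that proposition. They localize the stress, add the pipes, and define the new amplitude and frequency, respectively.
\item Section~\ref{S:SF} proves Theorem~\ref{ThmA} and the two corollaries.
\item Section~\ref{S:MF} proves Theorem~\ref{ThmB}.
\end{itemize}

\subsection{Notation}
Fix an admissible $\zeta$, and let $D$ be given by \eqref{FP}. Let $h\in[\alpha_-,1/3]$ be the slope of a supporting line of $\zeta$ at $p=3$. Then $\alpha_+\ge1/3$ and
\begin{equation}\label{zeta}
 \zeta(p)\le\min\{\alpha_+p,\ 1+(p-3)h\}.
\end{equation}

For the parameters:
\begin{itemize}
\item Given $0<\kappa\le\alpha_-/40$ and $\Lambda$ sufficiently large in terms of $\kappa$ and $\zeta$, we put
\[
 \Gamma=\Lambda^\kappa,\qquad \epsilon=\Lambda^{h-1},\qquad \sigma=\Lambda^{(1+3h)/2},\qquad \mu=\Gamma^{-16}\epsilon .
\]
Thus $\Lambda^{1/2}\le\sigma\le\Lambda$, $\mu\ge\Lambda^{-2}$ and $\sqrt\epsilon\,\Lambda/\sigma=\Lambda^{-h}$.
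\end{itemize}

For inequalities:
\begin{itemize}
\item In Sections~\ref{S:aux} and \ref{S:glue}--\ref{S:new}, constants in $\lesssim$ and $\simeq$ depend only on $\zeta$ and $\kappa$. The letter $L$ denotes a power $(\log\Lambda)^{C}$, where $C=C(\zeta,\kappa)$ may change from line to line. So $L\ll\Gamma$.
\item For functions of $(y,s)\in\R^3\times\R$, we write $f=O(a)$ if
\[
 |\partial^\gamma f|\le L^{1+|\gamma|}\,|\gamma|!^2\,a\qquad\text{for every multi-index }\gamma .
\]
This is a Gevrey bound on \emph{all} derivatives. The size $a$ may be a function, and then the bound is pointwise.
\end{itemize}

For cutoffs:
\begin{itemize}
\item In local coordinates, $|y|$ is the maximum norm and $Q(r)=[-r,r]^4$.
\item We fix a function $\phi:\R\to[0,1]$ of Gevrey class $2$, supported in $(-1,1)$ and equal to $1$ on $[-1/2,1/2]$. For several variables, $\phi$ denotes the tensor product.
\end{itemize}

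\section{Auxiliary results}\label{S:aux}

We first record the rules for the symbol $O$. Each is used a number of times that is bounded in terms of $\kappa$.

\begin{lem}\label{calculus}
\begin{enumerate}[label=\textup{(\roman*)}]
\item $O(a)O(b)=O(ab)$, and a derivative of $O(a)$ is $O(a)$. If $f=O(a)$ and all first derivatives of $G$ are $O(1)$, then $f\circ G=O(a\circ G)$.
\item Let $v=O(1/\Gamma)$ on $Q(2000)$, and let $X$ solve $(\partial_s+v\cdot\nabla)X=0$, $X(y,0)=y$. Then $X-y=O(1/\Gamma)$ on $Q(1000)$, both as a function of $(y,s)$ and as a function of $(X,s)$.
\end{enumerate}
\end{lem}

\begin{proof}
At a given point, set $\|f\|_r=\sum_\gamma r^{|\gamma|}|\partial^\gamma f|/(\gamma!\,|\gamma|!)$. Up to a change of $L$, the bound $f=O(a)$ means that $\|f\|_{1/L}\le La$ at every point. This norm is submultiplicative. For positive integers we have $(n_1+\dots+n_k)!\ge k!\,n_1!\cdots n_k!$. Hence $\|f\circ G\|_r\le\|f\|_{r'}$ when each component of $G$, minus its value at the point, has $\|\cdot\|_r\le r'$. This gives (i).

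For (ii), the displacement at time $\theta s$ of the trajectory through $(y,s)$ solves $g_\theta=-s\int_\theta^1v(y+g_{\theta'},\theta's)\,d\theta'$. By the composition inequality, the Picard iterates satisfy $\|g_\theta\|_{1/L}\le L/\Gamma$, and so does their limit. The forward flow is treated in the same way.
\end{proof}

In particular, an analytic function of $O(1)$ quantities that stay in a compact subset of its domain is $O(1)$. We will also use the cutoff
\begin{equation}\label{Theta}
 \Theta=\Lambda^{\phi-1}-\Lambda^{-1},\qquad\text{which satisfies}\qquad \Theta=O(\Theta+\Lambda^{-1}).
\end{equation}
It has the same support as $\phi$, and $\Theta\ge1/2$ where $\phi=1$.

We call a compactly supported vector field $f(y,s)$ \emph{balanced} if $\int f\,dy=\int y\times f\,dy=0$ for each $s$. The divergence of a compactly supported symmetric tensor is balanced. The converse is classical; see \cite{IO} for its use in convex integration.

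\begin{lem}\label{antidiv}
Let $r\ge1$ and $a>0$ be constants. If $f=O(a)$ is balanced and supported in $|y|<r$, then $f=\dv S$ for a symmetric tensor $S=O(r^2a)$ supported in $|y|<r$. For each $s$, $S(\cdot,s)$ depends linearly on $f(\cdot,s)$.
\end{lem}

\begin{proof}
First let $f$ be a scalar with zero integral. Put $f_0=f$, and let $f_j$ be $\int f_{j-1}\,dy_j$ times the multiple of $\phi(y_j/r)$ that has integral one. Then $f_3=0$, and $F_j=\int_{-\infty}^{y_j}(f_{j-1}-f_j)$ satisfies $\dv F=f$ and $F=O(ra)$.

For a balanced field, this gives $f_i=\partial_jF_{ij}$. The antisymmetric part of $F$ has zero integral, so it equals $\partial_kU_{ijk}$ with $U_{ijk}=-U_{jik}$. Take $S_{ij}=\frac12(F_{ij}+F_{ji})+\partial_k(U_{ikj}+U_{jki})$.
\end{proof}

The last lemma is a Littlewood--Paley decomposition with compactly supported kernels, similar to one in \cite{GKN}. Let $\mathcal S$ be the set of numbers $2^{-j}/\sigma$ in $[1/\Lambda,1/\sigma]$, and let $\rho_0\simeq1/\Lambda$ be the smallest. For a kernel $K$ on $\R^3$, write $K_\rho=\rho^{-3}K(\cdot/\rho)$.

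\begin{lem}\label{LP}
There are Gevrey functions $\omega,K'$ and a bounded function $K$, all supported in the unit ball, such that $\int\omega=1$ and
\[
 f=\omega_{1/\sigma}*f+(\rho_0^2\Delta)^{10}(K_{\rho_0}*f)+\sum_{\rho\in\mathcal S,\ \rho>\rho_0}(\rho^2\Delta)^{10}(K'_\rho*f).
\]
\end{lem}

\begin{proof}
Combining dilates of a radial bump, choose $\omega$ radial with $\widehat\omega-1$ vanishing to order $20$ at the origin. Then $(1-\widehat\omega(\xi))/(\xi\cdot\xi)^{10}$ is entire, and integrable on $\R^3$. By the Paley--Wiener theorem, $\delta_0-\omega=\Delta^{10}K$ with $K$ as claimed. Likewise $\omega_{1/2}-\omega=\Delta^{10}K'$. The function $K'$ is Gevrey because it is the convolution of $\omega_{1/2}-\omega$ with a fundamental solution. The sum telescopes.
\end{proof}

\section{The cascade}\label{S:step}

A \emph{state} is a tuple $(v,R,e,\lambda)$ of functions on $\T^3\times\R$. Here $v$ and the symmetric tensor $R$ are smooth and solve the Euler--Reynolds system
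\begin{equation}\label{ER}
 \partial_tv+\dv(v\otimes v)+\nabla\pi=\dv R,\qquad \dv v=0
\end{equation}
for some pressure $\pi$. The function $e>0$ is smooth and bounded, and $\lambda\ge10$ is continuous. The density $e$ is the energy reserved for the smaller scales. We call
\[
 \int_{\T^3}(|v|^2+e)\,dx\qquad\text{and}\qquad A=\sqrt{e/\epsilon}
\]
the \emph{total energy} and the \emph{amplitude} of the state. The \emph{frame} at $P=(x_0,t_0)$ with units $(\ell,\tau)$ is the system of coordinates
\[
 x=x_0+v(P)(t-t_0)+\ell y,\qquad t=t_0+\tau s .
\]

\begin{defn}
A state is \emph{$(\epsilon,\theta)$-regular} if for every $P$, in the frame at $P$ with units $\ell=1/\lambda(P)$ and $\tau=1/(\lambda A)(P)$, the following holds on $Q(1)$. The ratios $\lambda/\lambda(P)$ and $e/e(P)$ lie in $[1/2,2]$, and for all $\gamma$,
\[
 |\partial^\gamma(v-v(P))|\le|\gamma|!^2A(P),\qquad
 |\partial^\gamma e|\le2|\gamma|!^2e(P),\qquad
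 |\partial^\gamma R|\le\theta|\gamma|!^2e(P).
\]
\end{defn}

Regularity is preserved if we decrease $\epsilon$ or increase $\theta$. For $P=(x,t)$, we write $B(P)\subset\T^3$ for the closed ball of center $x$ and radius $1/\lambda(P)$.

\begin{prop}\label{step}
For every $\kappa$ there is $\Lambda_*(\kappa)\geq 100^{1/\kappa}$ with the following property. If $\Lambda\ge\Lambda_*(\kappa)$ and $(v,R,e,\lambda)$ is $(\epsilon,\Gamma^{-1})$-regular, then there is an $(\epsilon,\Gamma^{-2})$-regular state $(v',R',e',\lambda')$ with the same total energy at all times, such that for every $P=(x,t)$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\sigma\lambda\le\lambda'\le\Lambda^2\lambda$ and $\sigma^{-\alpha_+}A\le A'\le\Gamma^{-10}A$ at $P$.
\item $|v'-v|\le\Gamma\Lambda^{-h}A$ and $|\nabla(v'-v)|\le\Lambda^2\lambda A$ at $P$.
\item $B(P)$ contains two balls of radius $\Lambda^{-2}/\lambda(P)$ such that
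\[
|v'(x',t)-v'(x'',t)|\ge\Gamma^{-1}\Lambda^{-h}A(P)
\]
whenever $x'$ is in the first and $x''$ is in the second.
\item For every $p>0$, at time $t$,
\[
 \int_{\T^3}(A')^p(\lambda')^{\zeta(p)}\,dx\le\Gamma^{1+11p}\int_{\T^3}A^p\lambda^{\zeta(p)}\,dx .
\]
\item For every $\alpha\in[\alpha_-,\alpha_+]$, there are at least $\sigma^{D(\alpha)}/\Gamma$ points $P'=(x',t)$ with
\[
 \sigma\lambda(P)\le\lambda'(P')\le\Gamma^5\sigma\lambda(P),\qquad A'(P')\ge\sigma^{-\alpha}A(P),
\]
whose balls $B'(P')$, of radius $1/\lambda'(P')$, are disjoint and contained in $B(P)$.
\end{enumerate}
\end{prop}

We now construct $u$, assuming the proposition. Let $\Lambda_q=\Lambda_0+q$ with $\Lambda_0$ large. Let $\kappa_q$ be nonincreasing and tend to $0$ so slowly that $\Lambda_q\ge\Lambda_*(\kappa_q)$. Define $\Gamma_q,\epsilon_q,\sigma_q$ accordingly. Then $\Gamma_{q+1}\le\Gamma_q^2$ and $\epsilon_q/2\le\epsilon_{q+1}\le\epsilon_q$.

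Extend $E$ to a positive Gevrey function on $\R$, constant outside a compact set. The state $(0,0,2E(t),\lambda_0)$ is $(\epsilon_0,\Gamma_0^{-1})$-regular if $\lambda_0$ is a large constant. Iterating Proposition~\ref{step} gives $(\epsilon_q,\Gamma_q^{-1})$-regular states $(v_q,R_q,e_q,\lambda_q)$, with balls $B_q(P)$ and amplitudes $A_q=\sqrt{e_q/\epsilon_q}$. Note that $A_{q+1}$ differs from the amplitude $A'$ of the proposition by a factor in $[1,2]$.

Put $M_q=\Gamma_q\Lambda_q^{-h}A_q\le A_q$. By (a), $M_{q+1}\le\Gamma_q^{-8}M_q$, and by (b), $|v_{q+1}-v_q|\le M_q$. So $v_q$ converges uniformly to a continuous field $u$, and
\begin{equation}\label{tail}
 |u-v_q|\le2M_q,\qquad |u-v_{q+1}|\le2\Gamma_q^{-8}M_q .
\end{equation}
Also $e_q\to0$ and $R_q\to0$ uniformly. Hence $u$ is a weak solution of \eqref{Euler}, and $\frac12\int|u|^2\,dx=E(t)$. We study its scaling in Sections~\ref{S:SF} and~\ref{S:MF}.

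\section{Localization of the stress}\label{S:glue}

From here to the end of Section~\ref{S:new}, we fix an $(\epsilon,\Gamma^{-1})$-regular state.

\subsection{Cells}
The \emph{cell frame} at $P$ has units $\ell=\Gamma^{-2}/\lambda(P)$ and $\tau=\Gamma^{-10}/(\lambda A)(P)$. Let $Q_P(r)$ be the image of $Q(r)$. In a cell frame we subtract $v(P)$ from the velocity and measure it in units of $\ell/\tau=\Gamma^8A(P)$. Stresses and energy densities are measured in units of $(\ell/\tau)^2$. The system \eqref{ER} is unchanged, and on $Q_P(\Gamma^2)$,
\begin{equation}\label{cell}
 v=O(\Gamma^{-8}),\qquad e=O(\mu),\qquad e\simeq\mu,\qquad R=O(\mu/\Gamma).
\end{equation}

If $Q_P(\Gamma^2)$ and $Q_{P'}(\Gamma^2)$ meet, their units of length differ by a factor of at most $4$, and their units of time by a factor of at most $8$. Their relative velocity is $\lesssim\Gamma^{-8}$. So a bound $O(a)$ in one of these frames holds in the other. Sums over several frames are always taken after returning to the physical units.

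Choose a maximal family of points $P_i$ for which the sets $Q_{P_i}(1/20)$ are disjoint. We write $Q_i=Q_{P_i}$ and refer to the index $i$ as a \emph{cell}. The sets $Q_i(1/2)$ cover $\T^3\times\R$. For $1\le r\le\Gamma$, each $Q_i(r)$ meets $\lesssim r^4$ of the sets $Q_{i'}(r)$, by a volume count. Let $\Sigma$ be the sum over all cells of the functions $\phi(s)^2\phi(y)$. Then $1\le\Sigma\lesssim1$, and the functions
\[
 \chi_i=\phi(s)^2\phi(y)/\Sigma=O(1)
\]
form a partition of unity.

\subsection{Plates and rods}
We will move the stress into three disjoint regions per cell: one \emph{plate}, which is wide and brief, and two \emph{rods}, which are thin.

\begin{lem}\label{rods}
In each cell there are three functions
\[
 b_0=g(s)\phi(y/2),\qquad b_\pm=\phi(s)\,\eta_\pm(s)\,\beta_\pm(y),
\]
with nonnegative factors of size $O(1)$ and support in $\{|y|<11,\ |s|<1\}$, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
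\item the supports of all these functions, for all cells, are pairwise disjoint;
\item $g$ and $\beta_\pm$ are translates of fixed functions, $g$ is supported in $(-1/2,1/2)$, and $\int g^2=\int\beta_\pm^2=1$;
\item $\eta_+^2+\eta_-^2=1$ and $\int(\phi\,\eta_+\eta_-)^2\,ds\gtrsim1$.
\end{enumerate}
\end{lem}

\begin{proof}
In each cell choose an interval $I_i\subset(-1/2,1/2)$ of length $c_1$. We require the tripled intervals to be disjoint in physical time whenever $Q_i(100)$ meets $Q_{i'}(100)$. Each cell has boundedly many such neighbors, so a greedy choice works if $c_1$ is a small constant. The plates $\{|y|\le2,\ s\in I_i\}$ are then disjoint. Take $g$ supported in the interior of $I_i$.

Next choose points $y_\pm$ within distance $1/2$ of $(\pm10,0,0)$ so that the rods $\{|y-y_\pm|\le c_2,\ |s|\le1\}$ of all cells are disjoint. The frames are almost at rest with respect to each other, so each neighbor excludes a set of volume $\lesssim c_2^3$. A greedy choice works again. Take $\beta_\pm$ supported in $|y-y_\pm|<c_2$.

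A neighboring plate has width at most $16$ in these units, so it cannot meet both rods. The plate of the cell itself meets neither. The tripled intervals of the plates that meet one of the rods, together with the triple of $I_i$, are pairwise disjoint. Hence there is $\vartheta(s)=O(1)$, with values in $[0,\pi/2]$, that equals $\pi/4$ on $I_i$, equals $\pi/2$ during the plates that meet the rod $+$, and equals $0$ during those that meet the rod $-$. Set $\eta_+=\cos\vartheta$ and $\eta_-=\sin\vartheta$.
\end{proof}

\subsection{A local Newton iteration}
Sums over $j$ run over $\{0,+,-\}$.

\begin{lem}\label{linear}
Fix a cell $i$, and let $F=O(a)$ be a symmetric tensor on $Q_i(1)$, with $a$ constant. There are symmetric tensors $T_j=O(a)$, a divergence-free field $z=O(a)$ and a symmetric tensor $S=O(\Gamma^{-6}a)$ such that
\[
 \partial_sz+\dv(\chi_iF)=\dv\Big(\sum_jb_j^2T_j+S\Big)+\nabla\pi .
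\]
The functions $z,S,\pi$ are supported in $\{|y|<\Gamma,\ |s|<1\}$.
\end{lem}

\begin{proof}
Let $T_0(y)=\int\chi_iF\,ds$. Then $\chi_iF-b_0^2T_0=\phi(s)^2F'$ with $F'=O(a)$, and this tensor has zero integral in $s$ for every $y$. Let $m(s)=(\int y^\gamma F'\,dy)_{|\gamma|\le8}$ be the list of moments of $F'$. Define
\[
 m_\pm=m\mp\bar m\,\eta_\mp^2,\qquad
 \bar m=\frac{\int\phi^2\eta_+^2m\,ds}{\int(\phi\,\eta_+\eta_-)^2\,ds}.
\]
Then $m_\pm=O(a)$ and $\eta_+^2m_++\eta_-^2m_-=m$. Moreover $\int\phi^2\eta_+^2m_+\,ds=0$. Since $\int\phi^2m\,ds=0$, also $\int\phi^2\eta_-^2m_-\,ds=0$.

Let $T_\pm(\cdot,s)$ be the polynomial of degree at most $8$ for which $\beta_\pm^2T_\pm$ has the moments $m_\pm(s)$. It depends on $m_\pm(s)$ through a bounded linear map that is independent of $s$. Consequently
\[
 F^*=\chi_iF-\sum_jb_j^2T_j
\]
has zero integral in $s$ for every $y$, and zero moments up to order $8$ in $y$ for every $s$. So $H=\int_{-\infty}^sF^*=O(a)$ is supported in $\{|y|<11,\ |s|<1\}$ and has the same vanishing moments.

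Let $Z=(-\Delta)^{-1}\dv H$ on $\R^3$. Then $Z=O(a)$. All derivatives of $H$ have vanishing moments up to order $8$, so a Taylor expansion of the Newtonian kernel gives $Z=O(\Gamma^{-8}a)$ for $|y|\ge\Gamma/2$. With $\Phi=\phi(y/\Gamma)$, we get
\[
 -\Delta(\Phi Z)=\dv H+f,\qquad f=O(\Gamma^{-8}a).
\]
The other two terms in this identity are balanced, so $f$ is balanced. By Lemma~\ref{antidiv}, $f=\dv S'$ with $S'=O(\Gamma^{-6}a)$. Set $z=-\curl\curl(\Phi Z)$. Then
\[
 \partial_sz=-\dv F^*-\dv\partial_sS'-\nabla\partial_s\dv(\Phi Z),
\]
which is the claim with $S=-\partial_sS'$.
\end{proof}

\begin{prop}\label{glue}
There are a solution $(\tilde v,\tilde R)$ of \eqref{ER} and a function $\tilde e$ such that $\int(|\tilde v|^2+\tilde e)\,dx=\int(|v|^2+e)\,dx$ at all times, and in every cell
\[
 \tilde v-v=O(\Gamma^3\mu),\qquad \tilde e-e=O(\mu/\Gamma),\qquad
 \tilde R=\sum_{i,j}b_{i,j}^2T_{i,j}+R^\flat .
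\]
Here the tensors $T_{i,j}=O(\mu/\Gamma)$ are symmetric and traceless, and $R^\flat=O(\mu/\Lambda)$.
\end{prop}

\begin{proof}
We keep the cells fixed and iterate. Suppose that the stress has the stated form with a remainder $R^\flat=O(a)$, where $a\le\mu/\Gamma$, and that the current velocity is $O(\Gamma^{-8})$ in each cell frame. This holds at the start by \eqref{cell}.

Apply Lemma~\ref{linear} to $F=R^\flat$ in every cell, and add $z=\sum_iz_i$ to the velocity. The supports of the $z_i$ have overlap $\lesssim\Gamma^4$, so $z=O(\Gamma^4a)$. Let $v^{(i)}$ be the current velocity minus $v(P_i)$. In the frame $i$, the derivative $\partial_s$ corresponds to $\partial_t+v(P_i)\cdot\nabla$. So the new stress has additional terms $b_{i,j}^2\,O(a)$, and the remainder
\[
 \sum_i\big(S_i+v^{(i)}\otimes z_i+z_i\otimes v^{(i)}\big)+z\otimes z
 =O(\Gamma^{-2}a+\Gamma^{-4}a+\Gamma^8a^2)=O(a/\Gamma).
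\]
Since $\int z_i\,dx=0$, the integral of the squared velocity increases by the integral of $2\sum_iv^{(i)}\cdot z_i+|z|^2=O(a/\Gamma)$. We subtract this function from the energy density.

After $\lceil1/\kappa\rceil$ iterations the remainder is $O(\mu/\Lambda)$. Finally, we absorb the traces of the $T_{i,j}$ in the pressure.
\end{proof}

\section{Thin pipes}\label{S:pipes}

In this section we work in one cell. Let $X$ be the Lagrangian coordinate of $\tilde v$ given by Lemma~\ref{calculus}(ii), and let $J=\nabla_yX=\Id+O(1/\Gamma)$. Then $\det J=1$, and the symbol $O$ has the same meaning in $(y,s)$ and in $(X,s)$.

Let $k$ run over the six vectors $(1,\pm1,0)$, $(1,0,\pm1)$, $(0,1,\pm1)$. The matrices $k\otimes k$ form a basis of the symmetric matrices, and their sum is $4\,\Id$. So for symmetric $M$ near $\Id$ we have $M=\sum_kG_k(M)^2\,k\otimes k$, with $G_k$ positive and analytic. Choose points $p_k$ so that the sets $\mathcal L_k=p_k+\R k+\Z^3$ are pairwise disjoint. The lines of $\sigma^{-1}\mathcal L_k$ will be the axes of pipes of width $1/\Lambda$. The natural length scale at $X$ is the Lipschitz function
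\[
 d(X)=\min\Big\{\frac1\sigma,\ \frac1\Lambda+\dist\Big(X,\bigcup_k\sigma^{-1}\mathcal L_k\Big)\Big\}.
\]
In a unit cube, the set $\{d\le\rho\}$ has volume $\lesssim(\sigma\rho)^2$. We write $f=O_d(a)$ if, in the coordinates $(X,s)$,
\[
 |\partial_X^\gamma\partial_s^nf|\le L^{1+|\gamma|+n}\,(|\gamma|+n)!^2\,d^{-|\gamma|}\,a\qquad\text{for all }\gamma,n .
\]
Let $V(\rho)$ be the power function on $[1/\Lambda,1/\sigma]$ with
\begin{equation}\label{V}
 V(1/\Lambda)=\Lambda^{-h},\qquad V(1/\sigma)=\sigma^{-\alpha_+}.
\end{equation}
If $h=1/3$, then $\sigma=\Lambda$ and $\alpha_+=1/3$, so the two conditions agree. The function $V$ is nonincreasing because $\alpha_+\ge1/3\geq h$. Since $\alpha_+\le1/2$, checking the two endpoints gives
\begin{equation}\label{Vlow}
 V(\rho)^2\ge\sigma^{-2}\rho^{-1}\ge\sigma^{-1}.
\end{equation}

\subsection{Inverting the divergence}
The first lemma will be used for very small errors.

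\begin{lem}\label{antidivd}
Let $f=O_d(a)$, with $a$ constant, be balanced and supported in $\{|y|<11,\ |s|<1\}$. Then $f=\dv_yS$ with $S=O_d(\Lambda a)$ symmetric and supported in $Q(16)$.
\end{lem}

\begin{proof}
Let $f=O_d(a)$ be a scalar with zero integral, and apply Lemma~\ref{LP} in the variable $X$. Each term except the first is the $X$-divergence of a field that is $O_d(a)$. Indeed, for the kernel $K'_\rho$ we put the derivatives on the kernel where $d\le4\rho$. Elsewhere we put them on $f$, as $d$ is comparable throughout a ball of radius $\rho$. For $K_{\rho_0}$ we always put them on $f$.

Derivatives of the first term $\omega_{1/\sigma}*f$ cost a factor $\sigma\le1/d$. The integrations in the proof of Lemma~\ref{antidiv} preserve this. Therefore $f=\dv_XF=\dv_y(J^{-1}F)$ with $F=O_d(a)$, and the cube containing the support grows by at most $1/\sigma$ in $X$. We conclude as in Lemma~\ref{antidiv}. The one derivative taken there costs a factor $\Lambda$.
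\end{proof}

Fix $b\in\{b_0,b_+,b_-\}$. A \emph{wave} of size $a$, scale $\rho\in[1/\Lambda,1/\sigma]$ and order $n$ is a sum of boundedly many products
\[
 c\cdot\big((\rho^2\Delta)^n\Psi\big)(X).
\]
Here $c=O(a)$ is supported in the support of $b$. The scalar $\Psi$ is supported in $\{d\lesssim\rho\}$ and satisfies $\Psi(\rho\,\cdot)=O(1)$. A wave is $O_d(a)$. Its size, scale and order are preserved under multiplication by $O(1)$ functions and under $D_s=\partial_s+\tilde v\cdot\nabla$. Integration by parts shows that its integral in space is $O(a\rho^{2n})$.

The next lemma is a version of the local inverse divergence of \cite{BMNV}.

\begin{lem}\label{waves}
A vector-valued wave of size $a\le1$, scale $\rho$ and order $n\ge8$ equals $\dv_yS+f$. Here $S$ is a symmetric wave of size $\rho a$ and scale $\rho$, and $f$ is a wave of size $\Lambda^{-4}$.
\end{lem}

\begin{proof}
Write one of the products as $c\,(\Delta\varphi)(X)$ with $\varphi=\rho^2(\rho^2\Delta)^{n-1}\Psi$, and set
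\[
 S=J^{-1}\big(Jc\otimes\nabla\varphi+\nabla\varphi\otimes Jc-(Jc\cdot\nabla\varphi)\Id\big)J^{-T},
\]
where $\nabla\varphi$ is evaluated at $X$. The terms of $\dv_yS$ in which the derivative falls on $\nabla\varphi$ add up to $c\,\Delta\varphi$. Both $S$ and the remaining terms are waves of size $\rho a$ and order $n-1$. Repeat this eight times and use $\rho\le\Lambda^{-1/2}$.
\end{proof}

\subsection{The perturbation}

\begin{prop}\label{pipes}
Let $T=O(\mu/\Gamma)$ be symmetric and traceless, and let $r(s)=O(\mu)$ satisfy $r\simeq\mu$. There are a divergence-free field $w$, supported in the support of $b$, and a symmetric tensor $S$, supported in $Q(16)$, such that
\begin{gather}
 \partial_sw+\dv\big(\tilde v\otimes w+w\otimes\tilde v+w\otimes w+b^2T\big)=\dv S+\nabla(b^2r),\label{pipeeq}\\
 w=O_d\big(\Gamma^{-8}V(d)\big),\qquad S=O_d\big(\Gamma^{-8}\epsilon V(d)^2\big),\label{pipesize}\\
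 \int(|w|^2+2\tilde v\cdot w)\,dy=3r\int b^2\,dy+O(\mu/\Lambda).\label{pipeenergy}
\end{gather}
Suppose that at some time $b\gtrsim1$ on a ball of radius $\simeq1$. Then this ball contains two points at distance $\lesssim1/\Lambda$ such that $w=0$ at one and $|w|\gtrsim\Gamma^{-8}\Lambda^{-h}$ at the other.
\end{prop}

\begin{proof}
Let $\Psi_k(X)=\phi(C\Lambda\dist(X,\sigma^{-1}\mathcal L_k))$, with the Euclidean distance and with $C$ so large that the six supports are disjoint. Put
\[
 \varphi_k=c_k\frac\Lambda\sigma\,\Lambda^{-4}(\Lambda^{-2}\Delta)^8\Psi_k,\qquad \psi_k=\Delta^2\varphi_k ,
\]
where $c_k\simeq1$ is chosen so that $\psi_k^2$ has mean one. These functions are constant in the direction $k$. Define
\[
 a_k=b\sqrt r\;G_k\big(J(\Id-T/r)J^T\big)=O(\sqrt\mu),\qquad k^*=J^{-1}k .
\]
Then $\sum_ka_k^2\,k^*\otimes k^*=b^2(r\,\Id-T)$. We set
\[
 w=\curl_y\Delta_X\sum_ka_k\,J^T(k\times\nabla\varphi_k)(X),
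\]
where $\Delta_X$ acts on each component in the coordinates $(X,s)$. The vector potential has zero integral, so $w$ is balanced.

We have $\curl_y(J^T\Omega(X))=J^{-1}(\curl\Omega)(X)$ for any field $\Omega$, and $\curl(k\times\nabla\varphi)=k\Delta\varphi$ when $k\cdot\nabla\varphi=0$. Hence
\[
 w=w^0+w^c,\qquad w^0=\sum_ka_k\,\psi_k(X)\,k^* .
\]
Both parts are waves of scale $1/\Lambda$ and order $8$. The size of $w^0$ is $\sqrt\mu\,\Lambda/\sigma=\Gamma^{-8}\Lambda^{-h}$, and that of $w^c$ is smaller by a factor $\Lambda$. This proves the bound for $w$. It also proves the last assertion: take a point where $|\psi_k|$ is maximal and a nearby point on the boundary of the same pipe.

Since $k^*\cdot\nabla_y[\psi_k(X)]=0$, equation \eqref{pipeeq} asks that $\dv S$ be equal to
\begin{equation}\label{errors}
 \big(D_sw+w\cdot\nabla\tilde v\big)+\sum_k(\psi_k(X)^2-1)\dv(a_k^2\,k^*\otimes k^*)+\dv\big(w\otimes w-w^0\otimes w^0\big).
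\end{equation}
We treat the three terms separately.
\begin{itemize}
\item The first is a wave of size $\Gamma^{-8}\Lambda^{-h}$, scale $1/\Lambda$ and order $8$. Lemma~\ref{waves} gives a stress of size $\Gamma^{-8}\Lambda^{-h-1}=\Gamma^{-8}\epsilon V(1/\Lambda)^2$, supported in $\{d\lesssim1/\Lambda\}$.
\item The mean of $\psi_k^2$ over any ball of radius $\rho\in\mathcal S$ is $\lesssim(\sigma\rho)^{-2}$. Apply Lemma~\ref{LP} to $\psi_k^2$. The function $\omega_{1/\sigma}*\psi_k^2-1$ has period $1/\sigma$ and mean zero, so it equals $(\sigma^{-2}\Delta)^{10}\Psi$ with $\Psi(\cdot/\sigma)=O(1)$. Thus the second term is a sum over $\rho\in\mathcal S$ of waves of size $\mu(\sigma\rho)^{-2}\le1$, scale $\rho$ and order $10$. Lemma~\ref{waves} gives stresses of size $\mu\sigma^{-2}\rho^{-1}$ supported in $\{d\lesssim\rho\}$. By \eqref{Vlow}, their sum is $O_d(\mu V(d)^2)$.
\item The tensor in the third term is $O_d(\mu\Lambda/\sigma^2)$ and supported in $\{d\lesssim1/\Lambda\}$. So it is also $O_d(\mu V(d)^2)$.
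\end{itemize}
What remains of \eqref{errors} is $O_d(\Lambda^{-4})$. It is balanced, because it is $\partial_sw$ plus the divergence of a compactly supported symmetric tensor. By Lemma~\ref{antidivd} it is the divergence of a stress $O_d(\Lambda^{-3})$. Since $\Lambda^{-3}\le\mu V^2$, this proves \eqref{pipeeq} and \eqref{pipesize}.

Finally, $|w^0|^2-3rb^2=\sum_ka_k^2|k^*|^2(\psi_k^2-1)$ and $\tilde v\cdot w$ are sums of waves of size at most $1$ and order at least $8$. Their integrals are $O(\Lambda^{-8})$. The function $|w|^2-|w^0|^2$ is $O_d(\mu\Lambda/\sigma^2)$, and its support has volume $\lesssim\sigma^2/\Lambda^2$. Integrating in the variable $X$ gives \eqref{pipeenergy}.
\end{proof}

\section{The new amplitude and frequency}\label{S:new}

We now finish the proof of Proposition~\ref{step}. Write $X_i$ for the Lagrangian coordinate of the cell $i$, defined on $Q_i(1000)$, and put $d_i=d(X_i)$. We call $i'$ a \emph{neighbor} of $i$ if $Q_{i'}(40)$ meets $Q_i(40)$, allowing $i'=i$. All these coordinates are transported by $\tilde v$. So on $Q_i(40)$, the coordinate of a neighbor is a bi-Lipschitz function of $X_i$ that does not depend on time.

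\subsection{The multipliers}
Fix a cell $i$. If $c$ is a small constant, then on at least half of the cube $|X_i|<1$ we have $d_{i'}\ge c/\sigma$ for all neighbors $i'$. So this cube contains $1/\sigma$-separated points $Y_1,\dots,Y_{n_*}$, with $\sigma^3\lesssim n_*\le\sigma^3$, such that for a smaller constant $c'$,
\begin{equation}\label{far}
 d_{i'}\gtrsim1/\sigma\quad\text{on }\{|X_i-Y_n|\le c'/\sigma\},\qquad\text{for all $n$ and all neighbors $i'$}.
\end{equation}
We attach to these points the weights
\[
 W_n=\inf_{p>0}\big(\sigma^{3-\zeta(p)}/n\big)^{1/p},
\]
which are modeled on Jaffard's saturating functions \cite{J00}. Directly from the definition,
\begin{equation}\label{Wn}
 W_n\le\sigma^{-\alpha_-},\qquad
 \sum_nW_n^p\,\sigma^{\zeta(p)-3}\le\sum_n\frac1n\le L,\qquad
 W_n\ge\sigma^{-\alpha}\ \text{ if }\ n\le\sigma^{D(\alpha)} .
\end{equation}
For $\rho\in\mathcal S$, mollifying an indicator function gives a cutoff $0\le\Xi_\rho\le1$ with $\Xi_\rho=O_d(1)$, equal to $1$ on $\{d\le2\rho\}$ and supported in $\{d\le4\rho\}$. With $\Theta$ as in \eqref{Theta}, define
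\[
 W(X)^2=\sum_{\rho\in\mathcal S}V(\rho)^2\,\Xi_\rho(X)+\sum_nW_n^2\,\Theta\Big(\frac{\sigma(X-Y_n)}{c'}\Big),
 \qquad
 e_i^\sharp=\epsilon\,\Theta\Big(\frac y{32},\frac s{32}\Big)W(X_i)^2 .
\]
The first sum is $\gtrsim V(d)^2$, and it is $O_d(V(d)^2)$. Also $W^2\le L\Lambda^{-\alpha_-}\le L\Gamma^{-40}$. By \eqref{Theta} and \eqref{Vlow},
\begin{equation}\label{esharp}
 e_i^\sharp=O_d(e_i^\sharp+\epsilon/\Lambda),\qquad
 e_i^\sharp\gtrsim\epsilon V(d_i)^2\ge\epsilon/\sigma\quad\text{on }Q_i(16).
\end{equation}
Integrating in the variable $X_i$, we find that $m_i(s)=\int e_i^\sharp\,dy=O(\Gamma^{-40}\epsilon)=O(\mu/\Gamma)$.

\subsection{The new state}
Let $\varpi(y)$ be the multiple of $\phi(y)$ with integral one. We set aside the energy of the $e_i^\sharp$ by putting
\[
 \hat e=\tilde e-\sum_im_i(s)\varpi(y)=e+O(\mu/\Gamma),
\]
and we give the energy $\hat e$ to the pipes. In the cell $i$ we have $\int\chi_i\hat e\,dy=\phi(s)^2\bar e(s)$, where $\bar e=O(\mu)$ and $\bar e\simeq\mu$. Let $r_0$ be a small constant multiple of $\mu$, and define $r_\pm\simeq\mu$ by $3r_\pm=\bar e-3r_0\int b_0^2\,dy$. By Lemma~\ref{rods},
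\[
 \sum_j3r_j\int b_j^2\,dy=\int\chi_i\hat e\,dy .
\]

Apply Proposition~\ref{pipes} to each triple $(b_{i,j},T_{i,j},r_{i,j})$. Let $m_i'(s)=O(\mu/\Lambda)$ be the sum of the three errors in \eqref{pipeenergy}; it is supported in $|s|<1$. Set
\[
 v'=\tilde v+\sum_{i,j}w_{i,j},\qquad R'=R^\flat+\sum_{i,j}S_{i,j},\qquad e'=\sum_i\big(e_i^\sharp-m_i'(s)\varpi(y)\big).
\]
The fields $w_{i,j}$ have disjoint supports, so $(v',R')$ solves \eqref{ER}. They have zero mean, so \eqref{pipeenergy} is unaffected by the change of frame. Thus the total energy is unchanged. By \eqref{esharp}, $e'\simeq\sum_ie_i^\sharp$. In cell units the new amplitude $A'=\sqrt{e'/\epsilon}$ therefore satisfies
\begin{equation}\label{Anew}
 \sigma^{-1/2}\le\sigma^{-\alpha_+}\lesssim A'\le L\Gamma^{-20},\qquad A'\gtrsim V(d_i)\quad\text{on }Q_i(16).
\end{equation}

Let $\ell_i$ be the unit of length of the cell $i$. We define the new frequency by
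\[
 \frac1{\lambda'(P)}=\Gamma^{-2}\min_{i:\,P\in Q_i(40)}\ell_i\,\delta_i(P),\qquad
 \delta_i=d_i+\sigma^{-1}\dist\big((y,s),Q(33)\big).
\]
Every point lies in some $Q_i(1)$, where $\delta_i\le1/\sigma$, and the units $\ell_i$ involved differ by a factor of at most $4$. So only cells with $P\in Q_i(37)$ can attain the minimum, and $\lambda'$ is continuous. Moreover,
\begin{equation}\label{lnew}
 \lambda'\simeq\Gamma^4\lambda/\delta,\qquad\text{where }\ \delta=\min_i\delta_i\in[1/\Lambda,1/\sigma].
\end{equation}

\subsection{Regularity of the new state}
Fix a point $P'$ and use the units of a cell that contains it. Consider the frame at $P'$ that moves with velocity $v'(P')$ and has the units
\[
 \ell_*=\Gamma/\lambda'(P')\simeq\delta(P')/\Gamma,\qquad \tau_*=\ell_*/A'(P').
\]
They are $\Gamma$ times larger than those in the definition of regularity. Let $Q_*$ be the unit cube of this frame. By \eqref{Anew} we have $\ell_*\le A'(P')^2$, so
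\begin{equation}\label{units}
 \ell_*\le\tau_*\le A'(P')\ll1,\qquad \tau_*^2\le\ell_*,\qquad \tau_*/\sigma\lesssim\ell_* .
\end{equation}
In this subsection, $O$ refers to derivatives in the new frame, on $Q_*$.

Let $Q_i(40)$ meet $Q_*$. The coordinates of the cell $i$ are affine functions of the new ones, with gradient $\lesssim\tau_*$. So the second derivatives of $X_i$ are $O(\tau_*^2)$. At $P'$, the first spatial derivatives of $X_i$ are $\lesssim\ell_*$. Since $X_i$ is transported by $\tilde v$, its time derivative at $P'$ is $\lesssim\tau_*|v'(P')-\tilde v(P')|$. This is $\lesssim\ell_*$ by \eqref{pipesize} and \eqref{Anew}. Hence all first derivatives of $X_i$ are $O(\ell_*)$.

Together with \eqref{units}, this shows that each $\delta_i$ varies by at most $L\delta(P')/\Gamma$ on $Q_*$. So $\lambda'/\lambda'(P')\in[1/2,2]$ there. If $Q_i(32)$ meets $Q_*$, then $d_i=\delta_i\ge\ell_*$ on $Q_*$. By Lemma~\ref{calculus}(i), a function that is $O_d(a)$ in such a cell is $O(a)$ in the new frame. Now \eqref{pipesize}, \eqref{esharp} and Proposition~\ref{glue} give the pointwise bounds
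\[
 e'=O(e'),\qquad R'=O(\Gamma^{-8}e'),\qquad v'-\tilde v=O(A').
\]
Also $\tilde v-\tilde v(P')=O(\tau_*)=O(A'(P'))$.

Finally, divide both units by $\Gamma$. Each derivative gains a factor $\Gamma^{-1}$, which absorbs the powers of $L$. The first bound shows that $e'/e'(P')\in[1/2,2]$ on the smaller cube. The other conditions follow, with the mean value theorem for $v'-v'(P')$ itself. So the new state is $(\epsilon,\Gamma^{-2})$-regular.

\subsection{End of the proof of Proposition~\ref{step}}
Recall that the unit of velocity of a cell is $\simeq\Gamma^8A$. Part (a) follows from \eqref{Anew} and \eqref{lnew}. Part (b) follows from \eqref{pipesize} and Proposition~\ref{glue}, since $V\le\Lambda^{-h}$ and $\epsilon\le\Lambda^{-h}$. For the rest, choose $i$ with $P\in Q_i(1/2)$. The slice of $Q_i(11)$ at time $t$ is contained in $B(P)$.

\begin{itemize}
\item Part (c). At time $t$ we have $\phi(s)=1$ and $\max\eta_\pm^2\ge1/2$. So the last assertion of Proposition~\ref{pipes} applies to one of the rods. Between the two points it provides, $\tilde v$ varies by at most $L\Gamma^{-8}/\Lambda$. In cell units $|\nabla v'|\le L\Gamma^{-8}\Lambda^{1-h}$. So the values of $v'$ on the balls of radius $1/(\Gamma\Lambda)$ around the two points differ by $\gtrsim\Gamma^{-8}\Lambda^{-h}$. In physical units this gives (c).

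\item Part (e). Take the points at time $t$ where $X_i=Y_n$, for $n\le\min(n_*,\sigma^{D(\alpha)})$. There are $\gtrsim\sigma^{D(\alpha)}$ of them, because $0\le D(\alpha)\le3$. At these points $A'\gtrsim\Gamma^8\sigma^{-\alpha}A(P)$ by \eqref{Wn}, and $\lambda'\simeq\Gamma^4\sigma\lambda(P)$ by \eqref{far} and \eqref{lnew}. Their mutual distances are $\gtrsim1/(\Gamma^2\sigma\lambda(P))$, so their balls are disjoint.

\item Part (d). Consider the slice of any $Q_i(1)$, in cell units, and let $d_*$ be the minimum of $d_{i'}$ over the neighbors. Then $\delta\ge d_*$. The amplitude $A'$ is at most $L$ times the larger of $V(d_*)$ and the weights $W_n$ of those cubes \eqref{far} that contain the point. On such cubes $\delta\simeq1/\sigma$. Therefore
\[
 \int(A')^p\delta^{-\zeta(p)}\,dy\le L^{1+p}\Big(\sum_{\rho\in\mathcal S}(\sigma\rho)^2V(\rho)^p\rho^{-\zeta(p)}+\sum_nW_n^p\sigma^{\zeta(p)-3}\Big).
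\]
The term in the first sum is a power function of $\rho$. By \eqref{V}, its values at $\rho=1/\Lambda$ and $\rho=1/\sigma$ are
\[
 \Lambda^{\zeta(p)-1-(p-3)h}\qquad\text{and}\qquad\sigma^{\zeta(p)-\alpha_+p}.
\]
Both are at most $1$ by \eqref{zeta}. With \eqref{Wn}, the integral is at most $L^{1+p}$. In physical units, the integral of $(A')^p(\lambda')^{\zeta(p)}$ over the slice is thus at most $L^{1+p}\Gamma^{8p+4\zeta(p)}$ times that of $A^p\lambda^{\zeta(p)}$. Sum over $i$ and use $\zeta(p)\le p/2$.
\end{itemize}
This completes the proof of Proposition~\ref{step}.

\section{Structure functions and high-pass filters}\label{S:SF}

We return to the solution $u$ of Section~\ref{S:step}. We fix $t$ and drop it from the notation. All estimates below are uniform in $t$, and constants do not depend on $q$. Let $N_q=\sigma_0\cdots\sigma_{q-1}$. By the choice of $\Lambda_q$ and $\kappa_q$, both $\Lambda_q$ and $\Gamma_0\cdots\Gamma_{q-1}$ are $N_q^{o(1)}$. So parts (a) and (d) give
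\begin{equation}\label{cascade}
 \lambda_q\ge N_q,\qquad \lambda_{q+1}=\lambda_q^{1+o(1)},\qquad A_q\gtrsim N_q^{-\alpha_+},\qquad
 \int A_q^p\lambda_q^{\zeta(p)}\,dx\le N_q^{o(1)}.
\end{equation}

The first lemma says that $A_q$ measures the oscillation of $u$ at the scale $1/\lambda_q$.

\begin{lem}\label{osc}
The oscillation of $u$ on $B_q(x)$ is $\lesssim A_q(x)$. Conversely, $B_q(x)$ contains two balls of radius $\Lambda_q^{-2}/\lambda_q(x)$ such that $|u(x')-u(x'')|\ge A_q(x)/\Lambda_q$ for all $x'$ in the first and $x''$ in the second.
\end{lem}

\begin{proof}
By regularity, $|v_q-v_q(x)|\le A_q(x)$ and $A_q\le2A_q(x)$ on $B_q(x)$. With \eqref{tail}, this gives the first claim. On the two balls of part (c), the values of $v_{q+1}$ differ by at least $\Gamma_q^{-2}M_q(x)$, while $|u-v_{q+1}|\le4\Gamma_q^{-8}M_q(x)$. This gives the second.
\end{proof}

The second lemma follows by iterating part (e).

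\begin{lem}\label{tree}
Let $\alpha\in[\alpha_-,\alpha_+]$. Any ball $B_{q_0}(x_0)$ is the root of a tree of nested balls in which each ball $B_q(x)$ of generation $q\geq q_0$ has $\lceil\sigma_q^{D(\alpha)}/\Gamma_q\rceil$ disjoint children. Generation $q$ consists of $N_q^{D(\alpha)+o(1)}$ balls, and on all of them $\lambda_q=N_q^{1+o(1)}$ and $A_q\ge N_q^{-\alpha+o(1)}$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{ThmA}]
Only the exponents remain to be computed. Let $0<\xi<\zeta(p)$, $\gamma=(\zeta(p)-\xi)/p$ and $w_q=v_{q+1}-v_q$. Then
\[
 |w_q(x+l)-w_q(x)|\lesssim\Lambda_q^2\,|l|^\gamma\big((A_q\lambda_q^\gamma)(x)+(A_q\lambda_q^\gamma)(x+l)\big).
\]
This follows from the gradient bound in (b) if $|l|\lambda_q\le1$ at one of the two points, and from $|w_q|\le A_q$ otherwise. By \eqref{cascade}, the integral of the $p$-th power is at most $|l|^{\zeta(p)-\xi}N_q^{-\xi+o(1)}$. Since $N_q$ grows at least geometrically, we may sum in $q$ and get
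\begin{equation}\label{upper}
 \int|u(x+l)-u(x)|^p\,dx\lesssim_{p,\xi}|l|^{\zeta(p)-\xi}.
\end{equation}

For the lower bound, note that the sum of two independent uniform vectors of length $\ell$ has density $(8\pi\ell^2|l|)^{-1}$ on $|l|\le2\ell$. By the triangle inequality,
\[
 S_p(\ell)\gtrsim_p\ell^{-3}\iint_{|x'-x''|\le\ell}|u(x')-u(x'')|^p\,dx'\,dx'' .
\]
Let $\alpha$ be the slope of a supporting line of $\zeta$ at $p$, so that $D(\alpha)=\alpha p+3-\zeta(p)$. Take the first generation $q$ of the tree in Lemma~\ref{tree} whose balls all have diameter at most $\ell$. Then $N_q=\ell^{-1+o(1)}$. By Lemma~\ref{osc}, each of these balls contributes at least $\ell^{6+\alpha p+o(1)}$ to the double integral. Hence
\[
 S_p(\ell)\ge\ell^{\,\alpha p+3-D(\alpha)+o(1)}=\ell^{\,\zeta(p)+o(1)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorC}]
Let $1<p<\infty$ and $\gamma=\zeta(p)/p<1$. Cubic partial sums are bounded on $L^p$. So \eqref{upper} and a Littlewood--Paley decomposition give
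\[
 \|u_{\ge N}\|_p\le N^{-\gamma+o(1)},\qquad \|\nabla(u-u_{\ge N})\|_p\le N^{1-\gamma+o(1)}.
\]
It follows that $S_p(\ell)^{1/p}\le2\|u_{\ge N}\|_p+\ell N^{1-\gamma+o(1)}$. Take $\ell=N^{-1-\xi}$ with $\xi>0$. By Theorem~\ref{ThmA}, the last term is much smaller than the left side. Letting $\xi\to0$, we get $\|u_{\ge N}\|_p^p=N^{-\zeta(p)+o(1)}$. Both formulas follow.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorD}]
The function $\zeta(p)=\min\{p/2,1+(p-3)h\}$ is admissible, with $\zeta(2)=1-h$ and $\alpha_-=h$. Take $E$ strictly decreasing. The bound \eqref{upper} with $p=2$ gives $u\in L^\infty_tH^s$. With $p$ large, it gives $u\in L^\infty_tC^\alpha$ by the Sobolev embedding. Continuity in time follows by interpolation, since $u$ is continuous.
\end{proof}

\section{The multifractal formalism}\label{S:MF}

\begin{proof}[Proof of Theorem~\ref{ThmB}]
By Lemma~\ref{osc} and \eqref{cascade}, at every point
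\begin{equation}\label{holder}
 \alpha_u(x)=\liminf_{q\to\infty}\frac{\log(1/A_q(x))}{\log\lambda_q(x)}\le\alpha_+ .
\end{equation}

We begin with the upper bound for the dimension. If $\alpha_u(x)<\alpha$, then $x$ belongs to infinitely many of the sets $\Omega_q=\{A_q\ge\lambda_q^{-\alpha}\}$. By Vitali's lemma, there are disjoint balls $B_q(x_n)$, centered in $\Omega_q$, whose fivefold dilates cover $\Omega_q$. Let $p>0$, and let $\gamma\ge0$ satisfy $\xi=\gamma-(\alpha p+3-\zeta(p))>0$. Since $A_q$ and $\lambda_q$ vary by bounded factors on each ball, \eqref{cascade} gives
\[
 \sum_n\lambda_q(x_n)^{-\gamma}\lesssim\int\lambda_q^{3-\gamma}\,(A_q\lambda_q^\alpha)^p\,dx\le N_q^{-\xi+o(1)} .
\]
This is summable in $q$, so $\mathcal H^\gamma\{\alpha_u<\alpha\}=0$. If $\alpha<\alpha_-$, we can take $\gamma=0$ and $p$ large, so the set is empty. Thus $\alpha_u\ge\alpha_-$ everywhere. Applying the estimate with exponents slightly larger than $\alpha$, and optimizing in $p$, we also get
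\begin{equation}\label{dimupper}
 \dim_{\mathcal H}\{\alpha_u\le\alpha\}\le D(\alpha),\qquad\alpha\in[\alpha_-,\alpha_+].
\end{equation}

For the lower bound, fix $\alpha\in[\alpha_-,\alpha_+]$ and a nonempty open set. Choose a ball $B_{q_0}(x_0)$ inside it, and let $\mathcal C$ be the nonempty compact set defined by the tree in Lemma~\ref{tree}. By \eqref{holder}, $\alpha_u\le\alpha$ on $\mathcal C$. Let $\nu$ be the probability measure on $\mathcal C$ that gives equal mass to the balls of each generation.

Given a small $r$, take the last generation $q$ whose radii are all at least $r$. Then $N_q=r^{-1+o(1)}$. A ball of radius $r$ meets only boundedly many disjoint balls of radius at least $r$. So its measure is at most $r^{D(\alpha)+o(1)}$. It follows that $\dim_{\mathcal H}\mathcal C\ge D(\alpha)$, and that $\nu$ vanishes on sets of dimension less than $D(\alpha)$.

If $\alpha=\alpha_-$, then $\alpha_u=\alpha$ on $\mathcal C$ and we are done. Otherwise, note that $D$ is concave and nondecreasing, that $D(\alpha_+)=3$, and that $D<3$ to the left of $\alpha_+$. Hence $D$ is strictly increasing on $[\alpha_-,\alpha_+]$. By \eqref{dimupper}, the set $\{\alpha_u<\alpha\}$ is a countable union of sets of dimension less than $D(\alpha)$. So $\nu\{\alpha_u=\alpha\}=1$, and this level set has dimension $D(\alpha)$.
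\end{proof}

\end{document}
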